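# Knot Floer homology is #P-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that computing the dimension of the knot Floer homology of a knot in $S^3$ is #P-hard. This remains true for slice knots of genus one with trivial Alexander polynomial, and for the top Alexander grading alone. Computing $\dim\widehat{HF}$ of an integer homology sphere is also #P-hard. The proof rests on two exact formulas. The first shows that the Floer homology of a fundamental shadow link counts Eulerian orientations of a graph. The second recovers this count from the Floer homology of satellite knots.

## 1. Introduction

All Floer groups have coefficients in $\mathbb F_2$.

### The problem and previous results

Can knot Floer homology be computed in polynomial time? The table of bigraded ranks of $\widehat{HFK}(K)$, written in binary, has size polynomial in the number of crossings, so the size of the output is no obstruction.

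Manolescu–Ozsváth–Sarkar [MOS] and Sarkar–Wang [SW] proved that $\widehat{HFK}$ and $\widehat{HF}$ are computable. No known general algorithm has polynomial running time.

For Khovanov homology, hardness is inherited from the Euler characteristic, because the Jones polynomial is #P-hard [JVW]. See [S+, KS] for recent work on that theory. This argument fails for knot Floer homology, whose Euler characteristic is the Alexander polynomial and is computable in polynomial time. Genus detection does not help either, since the genus problem in $S^3$ lies in NP $\cap$ co-NP [AHT, La].

Anghel and Juhász [AJ] recover the Jones polynomial from the generators of a knot Floer complex. However, their extra grading does not descend to $\widehat{HFK}$, and the homology that carries it is not a knot invariant. To my knowledge, not even NP-hardness was known for $\widehat{HFK}$ of knots in $S^3$ or for $\widehat{HF}$ of homology spheres.

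### New results

**Theorem 1.** *Given a diagram of a knot $K\subset S^3$, each of the following numbers is #P-hard to compute, under polynomial-time Turing reductions:*

* *(a) the total dimension $\dim\widehat{HFK}(K)$;*
* *(b) the total dimension $\dim\widehat{HF}(S^3_{+1}(K))$;*
* *(c) the dimension $\dim\widehat{HFK}(K,g(K))$ in the top Alexander grading.*

*All three remain #P-hard for smoothly slice knots. Problems (a) and (c) remain #P-hard for smoothly slice knots with genus one, unknotting number one and Alexander polynomial $1$.*

In particular, none of these numbers is computable in polynomial time unless P = NP.

An orientation of a 4-regular graph $\Gamma$ is *Eulerian* if each vertex has two incoming and two outgoing half-edges. Multiple edges and loops are allowed, and a loop has two orientations. Let $\mathrm{EO}(\Gamma)$ be the number of Eulerian orientations. We reduce from the following result.

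**Theorem (Guo–Williams [GW]).** *Computing $\mathrm{EO}(\Gamma)$ for planar 4-regular graphs is #P-hard.*

### The idea

Our construction resembles the mechanism of [AJ, §§7–8]. Anghel and Juhász place extra marked points $q_i$ between the strands of their diagram. Multiplicities at these points track a binary state on each strand, and their complex splits according to these states. With the extra gradings, the generators that sum to the easy Alexander polynomial also compute the hard Jones polynomial.

We place a marked point $q_i$ in every bounded face of a knot projection $\Gamma$ and drill out a circle through each one. The new gradings record a binary state on every edge, and Floer homology splits into summands of equal dimension indexed by the Eulerian orientations (Theorem 2).

As in [AJ], the marked points are not part of the knot type. We make them part of it by gluing a knot exterior into each drilled circle. The marked theory then appears as the leading coefficient of a polynomial whose values are dimensions of ordinary knot Floer homology (Theorem 3). Interpolation, in the manner of Valiant [V], finishes the proof. We use the observation from [AJ] that Floer generators can carry a hard count, but none of its theorems.

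## 2. Facts about sutured Floer homology

For a balanced sutured manifold put $d(M,\gamma)=\dim SFH(M,\gamma)$. For a link $L$ in a closed oriented 3-manifold, $d(L)$ means $d$ of the exterior with two meridional sutures on each boundary torus. Write $M(1)$ for $M$ minus an open ball, with one suture on the new boundary sphere. We use the following results of Juhász.

**(S1)** [J1, §9]. We have $d(K)=\dim\widehat{HFK}(K)$ for a knot in $S^3$, and $d(Y(1))=\dim\widehat{HF}(Y)$ for closed $Y$. For a connected balanced sutured manifold, $d(M(1))=2d(M)$. A product sutured manifold has $d=1$, and $d$ is multiplicative under disjoint union.

**(S2)** [J3, §9]. Replacing one suture by three parallel sutures doubles $d$.

**(S3)** *Adjunction and decomposition* ([J2, Theorems 1.3 and 3.11], [J3, §4]). Suppose $(M,\gamma)$ is strongly balanced, meaning that $\chi(R_+)=\chi(R_-)$ on each boundary component. Let $v_0$ be the standard vector field along $\partial M$, and let $\xi$ be a trivialisation of $v_0^\perp$.

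Let $S$ be a decomposing surface with components $S_i$, none of them closed. Assume each curve of $\partial S$ is either a coherently oriented suture or a homologically essential curve in $R(\gamma)$, with at most one curve in each component of $R(\gamma)$. Such a surface is nice in Juhász's sense. There are integers $c(S_i,\xi)$ such that
$$SFH(M,\gamma,\mathfrak s)\ne0\quad\Longrightarrow\quad\langle c_1(\mathfrak s,\xi),[S_i]\rangle\ge c(S_i,\xi).$$
If decomposition along $S$ gives $(M',\gamma')$, then $SFH(M',\gamma')$ is the direct sum of the groups $SFH(M,\gamma,\mathfrak s)$ for which equality holds for every $i$.

When $\partial S_i\subset R(\gamma)$, one has $c(S_i,\xi)=\chi(S_i)-r(S_i,\xi)$. Here $r$ is the rotation number, relative to $\xi$, of the normal to $S_i$ along $\partial S_i$.

A connected separating surface is zero in $H_2(M,\partial M)$, so the equality in (S3) holds for all $\mathfrak s$ or for none. This gives:

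**(S4)** If $S$ in (S3) is connected and separating, and $d(M',\gamma')\neq0$, then $d(M,\gamma)=d(M',\gamma')$.

## 3. Floer homology counts Eulerian orientations

Embed the complete graph on four vertices in an equatorial $S^2\subset S^3$, and remove a small open ball around each vertex. The result is a four-holed 3-sphere containing six arcs, with three arc endpoints on each boundary sphere. Call it a *tetrahedral piece*.

Let $\Gamma$ be a connected 4-regular graph. Take one tetrahedral piece for each vertex, and assign its boundary spheres to the four half-edges there. For each edge, glue the two corresponding spheres by any orientation-reversing diffeomorphism that matches the arc endpoints. The arcs form a link $L$ in a closed oriented 3-manifold. We say that $L$ is *modelled on* $\Gamma$. These are the fundamental shadow links of Costantino and Thurston [CT].

**Theorem 2.** *If $\Gamma$ has $n\ge1$ vertices and $L$ is an $\ell$-component link modelled on $\Gamma$, then*
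$$d(L)=2^{\,n+\ell}\,\mathrm{EO}(\Gamma).$$

*Proof.* Let $M$ be the exterior of $L$. Each edge $e$ gives a pair of pants $S_e\subset M$ with meridional boundary. These surfaces cut $M$ into $n$ *blocks* and cut $\partial M$ into $6n$ annuli. The boundary of a block consists of four pairs of pants, its *faces*, and six annuli, one for each pair of faces.

Put two meridional sutures inside each of the $6n$ annuli, with $R_-$ between them. Call the resulting sutures $\gamma$. Each component of $R_+$ is an annulus containing exactly one curve of $\bigcup_e\partial S_e$. By (S2),
$$d(M,\gamma)=2^{6n-\ell}d(L).\tag{1}$$

Let $\xi$ be given by the unit vector field tangent to the meridians. An orientation $o$ of $\Gamma$ co-orients each $S_e$; denote the resulting oriented surface by $S_e^o$. Its normal does not rotate relative to $\xi$, so $c(S_e^o,\xi)=-1$. For every $o$, (S3) applies to $\bigcup_e S_e^o$. The decomposed manifold therefore has Floer homology
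$$H_o=\bigoplus_{\mathfrak s\,:\ \langle c_1(\mathfrak s,\xi),[S_e^o]\rangle=-1\ \text{for all }e}SFH(M,\gamma,\mathfrak s).$$

*Step 1: if $o$ is Eulerian, then $\dim H_o=2^{7n}$.*

After the decomposition, each block has two faces in $R_+$, numbered $1,2$, and two in $R_-$, numbered $3,4$. A new suture appears along each boundary curve of faces $3$ and $4$. So the annulus $12$ has two sutures, the annulus $34$ has four, and each of the other four annuli has three.

Remove two sutures from every annulus except $12$. By (S2), this divides $d$ of the block by $2^5$.

The complement in $S^3$ of neighbourhoods of the edges $12$ and $34$ is $S^2\times[0,1]$. The other four edges are disjoint spanning arcs of the equatorial annulus, so they are vertical. Hence the block is $F\times[0,1]$, where $F$ is a four-holed sphere. The remaining sutures are $\partial F\times\{\frac12\}$, two parallel copies of a curve $c_+\times\{1\}$, and two parallel copies of a curve $c_-\times\{0\}$. Each of $c_\pm$ cuts $F$ into two pairs of pants.

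Decompose along $F\times\{\frac12\}$. Then decompose the upper half along a vertical annulus parallel to $c_+$, lying to one side of the doubled curve. This yields a product over a pair of pants, and a product over a pair of pants with one suture tripled. By (S1), (S2) and (S4), the upper half has $d=2$. The same holds for the lower half, so (S4) gives $d=4$ for $F\times[0,1]$.

Each block thus contributes a factor $2^5\cdot4=2^7$.

*Step 2: $SFH(M,\gamma)$ is the direct sum of the $H_o$ over Eulerian $o$.*

Suppose $SFH(M,\gamma,\mathfrak s)\ne0$. Applying (S3) to both orientations of $S_e$ gives
$$|\langle c_1(\mathfrak s,\xi),[S_e]\rangle|\le1.$$
The parity of this number does not depend on $\mathfrak s$, because $c_1(\mathfrak s,\xi)-c_1(\mathfrak s',\xi)=2(\mathfrak s-\mathfrak s')$. It is odd, because $\Gamma$ has an Eulerian orientation and the corresponding $H_o$ is non-zero by Step 1.

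There is therefore a unique orientation $o$ with $\langle c_1(\mathfrak s,\xi),[S_e^o]\rangle=-1$ for all $e$. The four faces of a block, co-oriented outwards, sum to zero in $H_2(M,\partial M)$. So two of them evaluate to $-1$ and two to $+1$. This says that $o$ is Eulerian.

The two steps give $d(M,\gamma)=2^{7n}\mathrm{EO}(\Gamma)$. Now use (1). ∎

## 4. Producing sutures by gluing in a knot exterior

Let $M$ be a compact connected oriented 3-manifold whose boundary is a union of tori. Fix one boundary torus $T$. Let $\gamma$ consist of two parallel essential sutures on each of the other tori.

Glue the exterior $X_J$ of a knot $J\subset S^3$ to $T$ by an orientation-reversing homeomorphism, and call the result $M_J$. Let $\mu,\lambda\subset T$ be the images of the meridian and Seifert longitude of $J$. Write $M_\lambda$ for the Dehn filling of $M$ along $\lambda$, and $\gamma_\mu$ for two sutures of slope $\mu$ on $T$.

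**Theorem 3.** *Let $J$ be alternating with signature zero, and put $t=(\det J-1)/4$. If $\partial M\ne T$, then*
$$d(M_J,\gamma)=d(M_\lambda,\gamma)+t\cdot d(M,\gamma\cup\gamma_\mu).$$
*If $\partial M=T$, then*
$$\dim\widehat{HF}(M_J)=\dim\widehat{HF}(M_\lambda)+2t\cdot d(M,\gamma_\mu).$$

The formula is suggested by the immersed curves of Hanselman–Rasmussen–Watson [HRW], where $J$ contributes $t$ figure-eight curves, each running along a meridional arc. We need it in the presence of other boundary components, and we prove it using bordered sutured Floer homology.

### 4.1. Bordered input

We follow [LOT, Chapter 11]. The torus algebra has idempotents $\iota_0,\iota_1$. The elements $\rho_1,\rho_3$ go from $\iota_0$ to $\iota_1$, and $\rho_2$ goes from $\iota_1$ to $\iota_0$. The remaining basis elements are $\rho_{12}=\rho_1\rho_2$, $\rho_{23}=\rho_2\rho_3$ and $\rho_{123}=\rho_1\rho_2\rho_3$. The relations are $\rho_2\rho_1=\rho_3\rho_2=0$. We write a type D structure as $\delta=\sum_I\rho_I\otimes D_I$, with $\rho_\emptyset=1$.

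**(B1)** *Pairing* [Z, Theorem 1]. A manifold with one parametrised boundary torus, and sutures on the rest of its boundary, has invariants $\widehat{BSA}$ and $\widehat{BSD}$ over the torus algebra. They are defined like $\widehat{CFA}$ and $\widehat{CFD}$, using domains that avoid both the basepoint $z$ and the sutured boundary. They agree with those invariants when there is no other boundary.

For bordered sutured diagrams, $\widehat{BSA}\boxtimes\widehat{BSD}$ computes $SFH$ of the glued diagram, provided one diagram is admissible. In particular, for two manifolds glued along their parametrised tori it computes $SFH((M_1\cup M_2)(1))$. The extra puncture comes from $z$.

**(B2)** Let $J$ and $t$ be as in Theorem 3. By [OS2] and [P, Lemma 7], $CFK^-(J)$ is homotopy equivalent to the direct sum of the unknot complex and $t$ squares of side length one. So by [LOT, Theorems 11.26 and A.11], with framing zero,
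$$\widehat{CFD}(X_J)\simeq\widehat{CFD}(X_{\rm unknot})\oplus\mathsf{Sq}^{\oplus t}.$$
Here $\mathsf{Sq}$ has generators $a,b,c,e$ in $\iota_0$ and $y_1,\dots,y_4$ in $\iota_1$, with
$$\begin{aligned}
\delta a&=\rho_3y_1+\rho_1y_4,&\delta b&=\rho_1y_2,&\delta y_1&=\rho_2b,&\delta y_2&=0,\\
\delta c&=\rho_3y_3+\rho_{123}y_4,&\delta e&=\rho_{123}y_2,&\delta y_3&=\rho_2e,&\delta y_4&=0.
\end{aligned}$$
The $\alpha$-arc occupied by the generators in $\iota_0$ is the meridian of $J$.

### 4.2. The square is the invariant of a sutured collar

Let $N=T^2\times[0,1]$. Parametrise one boundary torus as for $X_J$, and put two sutures of slope $\mu$ on the other.

**Proposition 4.** $\widehat{BSD}(N)\simeq\mathsf{Sq}$.

*Proof.* We list the possible arrows in a diagram for $N$, and then determine their coefficients by two gluings.

**The diagram.** Identify opposite sides of $[0,10]^2$ and remove a small disc around the corner point. The horizontal and vertical sides become the arcs $\alpha_h$ and $\alpha_v$. Remove small discs at $(3,5)$ and $(7,5)$; these holes are sutured boundary. Add three closed curves:

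* $\alpha_0$, the boundary of $[2,8]\times[4,6]$;
* $\beta_1$, the vertical circle $\{4\}\times[0,10]$;
* $\beta_2$, the polygonal curve through $(2,0)$, $(2,2)$, $(0,2)=(10,2)$, $(6,2)$, $(6,8)$, $(10,8)=(0,8)$, $(2,8)$, $(2,10)$.

The figure names the regions and intersection points. Stars mark the holes.

```
         q     p
    +----+-----+-------------------+
    | R3 |     |        R0 (z)     |
 r+ +----+     |      +------------+ r+
    |          |u+    |v+          |
    |    +-----+------+-----+      |
    | O  |  *  |  Q   |  *  |  E   |
    |    +-----+------+-----+      |
    |          |u-    |v-          |
 r- +----+     |      +------------+ r-
    | R2 |     |        R1         |
    +----+-----+-------------------+
         q     p
```

Orient the surface so that $R_i$ has type D label $\rho_i$ for $i=1,2,3$. Then the generators occupying $\alpha_v$ lie in $\iota_0$.

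The curves $\beta_1,\beta_2$ are parallel vertical meridians of a solid torus. Regard the two holes as basepoints. They are joined by a horizontal arc inside $\alpha_0$, and by the complementary horizontal arc, which misses $\beta_1\cup\beta_2$. So they specify the core of the solid torus. The diagram thus represents the exterior of the core with two vertical sutures, which is $N$.

There are eight generators:
$$\begin{aligned}
a&=u_-r_+,&b&=u_-r_-,&c&=u_+r_+,&e&=u_+r_-,\\
y_1&=u_-q,&y_2&=pv_-,&y_3&=u_+q,&y_4&=pv_+.
\end{aligned}$$

**Possible arrows.** Let a domain from $\mathbf x$ to $\mathbf y$ have multiplicities $m_1,m_2,m_3,o,k,j$ in $R_1,R_2,R_3,O,Q,E$, and zero elsewhere. The corner conditions give the equality of 0-chains
$$\begin{aligned}
\mathbf y-\mathbf x={}&m_1p+(m_3-m_2)q+(o+k-m_1)u_--(o+k)u_+\\
&+(m_1-k-j)v_-+(k+j)v_+\\
&+(j-o+m_2-m_1)r_-+(o-j-m_3)r_+.
\end{aligned}\tag{2}$$
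The overall sign is fixed by the fact that a $\rho_1$-arrow ends in $\iota_1$. By (2), the periodic domains are the multiples of $O+E-Q$, so the diagram is admissible.

A domain contributing to $D_I$ is non-zero and non-negative, with $m_i=1$ for $i\in I$ and $m_i=0$ otherwise.

*Case $m_1=0$.* Either both generators contain $p$ or neither does. If both do, all coefficients of $u_\pm,r_\pm,q$ in (2) vanish, which forces the domain to be zero. If neither does, the coefficient of $v_+$ gives $k=j=0$, and $o\in\{0,1\}$. Equation (2) and the idempotents leave these possibilities:

| $I$ | $o=0$ | $o=1$ |
|---|---|---|
| $\emptyset$ | none | $e\to a$ |
| $2$ | $y_1\to b,\ y_3\to e$ | $y_3\to a$ |
| $3$ | $a\to y_1,\ c\to y_3$ | $e\to y_1$ |
| $23$ | none | $y_3\to y_1$ |

The domain from $e$ to $a$ is the octagon $O$. Its Euler measure is $-1$ and its point measures sum to $1$. Its index is therefore $0$ by [Li, Corollary 4.10], and it does not contribute.

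*Case $m_1=1$.* Now $p\in\mathbf y$, so $\mathbf y\in\{y_2,y_4\}$, the label $I$ is $1$ or $123$, and $\mathbf x$ lies in $\iota_0$. The coefficients of $u_+,r_+,v_+$ in (2) give
$$[u_+\in\mathbf x]+[r_+\in\mathbf x]=m_3+[v_+\in\mathbf y],$$
where brackets denote indicators.

Put $G=\langle a,e\rangle$. We have shown that $D_\emptyset=D_{12}=0$, and that the only possible components of the other maps are
$$\begin{aligned}
D_1&:\ b\to y_2,\quad G\to y_4;&D_2&:\ y_1\to b,\quad y_3\to G;\\
D_3&:\ G\to y_1,\quad c\to y_3;&D_{123}&:\ G\to y_2,\quad c\to y_4;\\
D_{23}&:\ y_3\to y_1.
\end{aligned}\tag{3}$$

**First gluing.** Take a second punctured square torus with the same arcs and corner labels and the opposite orientation. Give it a hole in the centre and a single curve $\beta_W$ parallel to the corner puncture. Its type A module $W$ has generators $w_0,w_2$ in $\iota_0$ and $w_1,w_3$ in $\iota_1$. The only permitted regions are three boundary rectangles, so the diagram is nice. Apart from the idempotent action, the only operations are
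$$m_2(w_{i-1},\rho_i\rho_{i+1}\cdots\rho_j)=w_j\qquad(1\le i\le j\le3).$$

In the glued diagram, $\beta_W,\beta_1,\beta_2$ bound a pair of pants whose only hole is the one at $z$. Slide $\beta_W$ over $\beta_1$ and $\beta_2$. It becomes a small circle around that hole, disjoint from all $\alpha$-curves, so the new diagram has no generators.

The new diagram is admissible. Indeed, $R_0,\dots,R_3$ have merged with the region containing the hole of $W$, so every periodic domain is still a multiple of $O+E-Q$. By (B1), $W\boxtimes\widehat{BSD}(N)$ is acyclic.

By (3), this complex is the direct sum of six complexes:
$$w_0b\to w_1y_2,\qquad w_1y_1\to w_2b,\qquad w_2c\to w_3y_3,\qquad w_0c\to w_3y_4,$$
$$w_0G\to\langle w_1y_4,w_3y_2\rangle,\qquad w_1y_3\to w_2G\to w_3y_1.$$
The last may also have an arrow $w_1y_3\to w_3y_1$ coming from $D_{23}$.

Acyclicity of the first four gives
$$D_1b=y_2,\qquad D_2y_1=b,\qquad D_3c=y_3,\qquad D_{123}c=y_4.$$
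Acyclicity of the fifth says that
$$(D_1,D_{123}):G\to\langle y_4\rangle\oplus\langle y_2\rangle\quad\text{is an isomorphism.}\tag{4}$$
The differential of the sixth has rank two. Its rank would be at most one if $D_2y_3=0$ or $D_3|_G=0$. Hence $e':=D_2y_3\ne0$ and $D_3|_G\ne0$. Since the differential squares to zero, $D_3e'=0$.

**Second gluing.** Fill $N$ with the solid torus whose meridian is horizontal. The standard type A module of this solid torus has one generator $w$, in $\iota_1$, with operations $m(w,\rho_2,\rho_{12},\dots,\rho_{12},\rho_1)=w$. Since $D_{12}=0$, the box tensor product is $\langle y_1,\dots,y_4\rangle$ with differential $D_1D_2$.

The filled manifold is a solid torus with two longitudinal sutures, which is a product. By (B1) and (S1), the homology has dimension two, so $D_1D_2$ has rank one. We have $D_1D_2y_1=y_2$ and $D_1D_2y_3=D_1e'\in\langle y_4\rangle$. Therefore $D_1e'=0$.

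**Conclusion.** By (4), $D_{123}e'=y_2$. Let $a'\in G$ be the preimage of $(y_4,0)$ under (4). Then $a',e'$ is a basis of $G$, and $D_3a'=y_1$.

In this basis $\delta$ is the differential of $\mathsf{Sq}$, except that possibly $\delta y_3=\rho_2e'+\rho_{23}y_1$. In that case, replace $y_3$ by $y_3+\rho_2a'$. This removes the extra term and changes nothing else, because $\rho_2\rho_1=\rho_3\rho_2=0$. ∎

*Proof of Theorem 3.* Parametrise $T$ using the gluing map, and choose an admissible diagram for $M$. Pair $\widehat{BSA}(M)$ with the splitting in (B2). Gluing in the unknot exterior gives $M_\lambda$, and gluing in $N$ gives $(M,\gamma\cup\gamma_\mu)$. By (B1) and Proposition 4,
$$d\big((M_J,\gamma)(1)\big)=d\big((M_\lambda,\gamma)(1)\big)+t\cdot d\big((M,\gamma\cup\gamma_\mu)(1)\big).$$
Both formulas now follow from (S1). ∎

## 5. The reduction

### 5.1. From plane graphs to knot projections

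**Lemma 5.** *Computing $\mathrm{EO}(\Gamma)$ is #P-hard for plane 4-regular graphs that are projections of knots.*

*Proof.* Since $\mathrm{EO}$ is multiplicative over components, the Guo–Williams theorem lets us start with a connected plane 4-regular graph $\Gamma$ on $n\ge1$ vertices. It is the projection of a link, say with $r$ components. Choose $r-1$ crossings that form a spanning tree on the set of components.

Replace each chosen crossing by a row of $k=2n+2$ crossings joined by $k-1$ bigons. Since $k$ is even, the four ends of the row are connected as in a smoothing of the old crossing. Each replacement merges two components, so the new graph $\Gamma'$ is a knot projection.

Orient the four ends of a row. In an Eulerian extension, the net flow across every bigon equals the net flow through the two left ends. So an extension exists exactly when two ends point in and two point out. There is one extension if the net flow is $\pm2$, and there are $2^{k-1}$ if it is $0$. Hence
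$$\mathrm{EO}(\Gamma')\equiv\mathrm{EO}(\Gamma)\pmod{2^{k-1}-1}.$$
Since $\mathrm{EO}(\Gamma)\le2^{2n}<2^{k-1}-1$, this determines $\mathrm{EO}(\Gamma)$. ∎

### 5.2. A marked point in every face

**Proposition 6.** *Let $\Gamma$ be a knot projection with $n\ge1$ vertices. One can construct in polynomial time a diagram of a link $K\cup U_1\cup\dots\cup U_{n+1}\subset S^3$ with the following properties.*

1. *$K$ is an unknot.*
2. *The $U_i$ bound disjoint discs $\Delta_i$, each meeting $K$ in at most $n+2$ points.*
3. *Give the link exterior two meridional sutures at $K$ and two sutures along the Seifert longitude at each $U_i$. Then $d=4^{n+1}\mathrm{EO}(\Gamma)$.*

*Proof.* Draw $\Gamma$ inside a disc $D$. Choose a point $q_i$ in each of its $n+1$ bounded faces, and let $P$ be $D$ minus small discs around these points. Then $P$ is a regular neighbourhood of $\Gamma$.

Write $S^3=(D\times S^1)\cup N(C)$, where $C$ is an unknot. Put $U_i=\{q_i\}\times S^1$ and $U=\bigcup U_i$. The exterior of $C\cup U$ is $P\times S^1$. The circle fibre is a meridian of $C$ and a Seifert longitude of each $U_i$. For a short arc $A\subset S^1$, let $K_0\subset D\times A$ be the unknot given by a descending diagram with projection $\Gamma$.

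*A link modelled on $\Gamma$.* Fill every boundary torus of $P\times S^1$ along the fibre. Call the closed manifold $Y$, and let $B$ be the union of the cores of the filling tori. One of these cores is $C$.

For each edge $e$, take a properly embedded arc $\kappa_e\subset P$ dual to $e$. The annulus $\kappa_e\times S^1$, capped by two filling discs, is a sphere meeting $K_0\cup B$ in three points. The arcs $\kappa_e$ cut $P$ into discs $P_v$, one for each vertex, and the spheres cut $Y$ into corresponding pieces.

Consider $S^3$ with the open book whose page is $P_v$. The piece at $v$ is this $S^3$ minus four balls centred on the binding. The link meets it in the four remaining arcs of the binding and in the two strands of the crossing. We may take these strands to be diagonals of two different pages. Two pages form a 2-sphere, so the piece is tetrahedral. Thus $K_0\cup B$ is modelled on $\Gamma$.

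*Merging $K_0$ and $C$.* Choose an edge $e$ adjacent to the unbounded face. In its sphere, take the arc that runs along $\kappa_e$ from $K_0$ to $\partial D$ and then radially to $C$. In a neighbourhood of this arc, insert a half twist between the two strands. This merges $K_0$ and $C$ into a knot $K$.

In $Y$, the operation only changes the gluing map along one sphere. So we obtain a link $L$ modelled on $\Gamma$ with $n+2$ components.

The operation takes place in $S^3\setminus N(U)$. In $S^3$ it is a band sum along an arc that crosses a splitting sphere for $K_0\cup C$ once. Hence $K=K_0\#C$ is an unknot.

The sutured manifold in property 3 is the exterior of $L$ with meridional sutures. By Theorem 2, it has $d=2^{n+(n+2)}\mathrm{EO}(\Gamma)$.

*The discs and the diagram.* Follow a spanning tree of the dual graph to choose disjoint arcs $\epsilon_i$ from $q_i$ to $\partial D$, away from the half twist. Each crosses $\Gamma$ at most $n+1$ times. Let $\Delta_i$ be $\epsilon_i\times S^1$ together with a meridian disc of $N(C)$. These discs satisfy property 2.

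To draw the link, draw $C$ as a circle surrounding $\Gamma$ and join it to $K_0$ by one crossing. Extend each $\epsilon_i$ just past $C$. Draw $U_i$ as a thin loop around this arc, passing over all strands on one side and under all strands on the other. The diagram has $O(n^2)$ crossings. ∎

### 5.3. Proof of Theorem 1(a)

Let $\Gamma$ and $K\cup U$ be as in Proposition 6. Let $J_m$ be the connected sum of $2m$ figure-eight knots. It is alternating and smoothly slice, with determinant $25^m$. Put $t_m=(25^m-1)/4$.

Replace each $N(U_i)$ by a copy of $X_{J_m}$. Glue the meridian of $J_m$ to the longitude of $U_i$, and the longitude of $J_m$ to the meridian of $U_i$. This is the usual infection construction. The ambient manifold is again $S^3$, and $K$ becomes the knot $K_m$ obtained by tying the strands through each $\Delta_i$ into $J_m$ with framing zero. A diagram of $K_m$ with $O(mn^3)$ crossings can be written down in time polynomial in $m$ and $n$.

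Since the discs $\Delta_i$ are disjoint, the infections can be done one at a time. Each is a satellite operation in which an unknotted companion is replaced by a slice one, so it preserves the smooth concordance class. As $K$ is an unknot, $K_m$ is slice.

For $I\subset\{1,\dots,n+1\}$, let $d_I$ be $d$ of the exterior of $K\cup\bigcup_{i\in I}U_i$, with meridional sutures at $K$ and longitudinal sutures at the $U_i$. Apply Theorem 3 at each of the $n+1$ tori in turn. Filling along the longitude of $J_m$ erases $U_i$, and the meridian of $J_m$ is the longitude of $U_i$. Therefore
$$\dim\widehat{HFK}(K_m)=f(t_m),\qquad\text{where}\quad f(t)=\sum_I d_I\,t^{|I|}.$$

The polynomial $f$ does not depend on $m$. By Proposition 6, it has degree $n+1$ and leading coefficient $4^{n+1}\mathrm{EO}(\Gamma)$.

Query an oracle for $\dim\widehat{HFK}(K_m)$ for $m=1,\dots,n+2$. The numbers $t_m$ are distinct, and they and the answers have polynomially many bits. Lagrange interpolation recovers $f$, and hence $\mathrm{EO}(\Gamma)$, in polynomial time. By Lemma 5, problem (a) is #P-hard.

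Every knot queried is slice. It is also non-trivial, since $f(t_m)>1$. ∎

### 5.4. Proof of Theorem 1(b)

Now let $K$ be any knot, let $U$ be a meridian of $K$, and put $M=S^3_{+1}(K)\setminus N(U)$. The curve $U$ is isotopic to the core of the surgery solid torus. This identifies $M$ with $X_K$ and takes the Seifert longitude of $U$ in $S^3$ to the meridian of $K$.

Infection along $U$ by $J_1$ turns $K$ into $K\#J_1$. Since $t_1=6$, the second formula of Theorem 3 gives
$$\dim\widehat{HF}\big(S^3_{+1}(K\#J_1)\big)-\dim\widehat{HF}\big(S^3_{+1}(K)\big)=12\dim\widehat{HFK}(K).$$
So two queries to (b) solve (a). If $K$ is slice, so is $K\#J_1$. ∎

### 5.5. Proof of Theorem 1(c) and the genus one statement

Let $K$ be a non-trivial slice knot, so that $\tau(K)=0$. Let $\mathcal F(K,i)\subset\widehat{CF}(S^3)$ be the knot filtration, and define the finite sum
$$h(K)=\sum_{i\in\mathbb Z}\Big(\dim H_*(\mathcal F(K,i))-[i\ge0]\Big).$$

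Let $\mathrm{Wh}(K)$ be the positive untwisted Whitehead double of $K$. It is slice, with genus one, unknotting number one and Alexander polynomial $1$. For $\tau(K)=0$ and zero twisting, Hedden's formula [H, Theorem 1.2] says that $\widehat{HFK}(\mathrm{Wh}(K))$ has dimensions
$$2h(K),\qquad4h(K)+1,\qquad2h(K)$$
in Alexander gradings $1,0,-1$. So either the top dimension or the total dimension determines $h(K)$.

By the description of $CFK^-$ in (B2), the filtered complex $\widehat{CF}(S^3)$ of $J_1$ is the direct sum of one generator in filtration level $0$ and twelve complexes $x\to y$ with $A(x)=A(y)+1$. By the Künneth formula [OS1, Theorem 7.1], the filtered complex of $K\#J_1$ is the tensor product of those of $K$ and $J_1$.

The single generator contributes $\mathcal F(K,i)$ to $\mathcal F(K\#J_1,i)$. Each summand $x\to y$ contributes the mapping cone of the inclusion
$$\mathcal F(K,i-A(y)-1)\hookrightarrow\mathcal F(K,i-A(y)),$$
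whose homology is $\widehat{HFK}(K,i-A(y))$. Summing over $i$ gives
$$h(K\#J_1)-h(K)=12\dim\widehat{HFK}(K).$$

Thus the top dimensions, or the total dimensions, for $\mathrm{Wh}(K)$ and $\mathrm{Wh}(K\#J_1)$ determine $\dim\widehat{HFK}(K)$. Diagrams of these doubles can be constructed in polynomial time. By §5.3, computing $\dim\widehat{HFK}(K)$ is #P-hard for non-trivial slice knots. This completes the proof of Theorem 1. ∎

**Scope.** Theorem 1 concerns exact computation, and the hard knots are satellites. The argument does not address hyperbolic knots, approximation of the dimension, or concordance invariants such as $\tau$.

## References

[AHT] I. Agol, J. Hass, W. Thurston, *The computational complexity of knot genus and spanning area*, Trans. Amer. Math. Soc. 358 (2006).

[AJ] C. Anghel, A. Juhász, *Quantum braid Floer homology*, arXiv:2601.08805.

[CT] F. Costantino, D. Thurston, *3-manifolds efficiently bound 4-manifolds*, J. Topol. 1 (2008).

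[GW] H. Guo, T. Williams, *The complexity of planar Boolean #CSP with complex weights*, J. Comput. System Sci. 107 (2020).

[H] M. Hedden, *Knot Floer homology of Whitehead doubles*, Geom. Topol. 11 (2007).

[HRW] J. Hanselman, J. Rasmussen, L. Watson, *Heegaard Floer homology for manifolds with torus boundary: properties and examples*, Proc. Lond. Math. Soc. 125 (2022).

[J1] A. Juhász, *Holomorphic discs and sutured manifolds*, Algebr. Geom. Topol. 6 (2006).

[J2] A. Juhász, *Floer homology and surface decompositions*, Geom. Topol. 12 (2008).

[J3] A. Juhász, *The sutured Floer homology polytope and taut depth-one foliations*, Geom. Topol. 14 (2010).

[JVW] F. Jaeger, D. Vertigan, D. Welsh, *On the computational complexity of the Jones and Tutte polynomials*, Math. Proc. Cambridge Philos. Soc. 108 (1990).

[KS] T. Kelomäki, D. Schütz, *On computational complexity of Khovanov homology*, arXiv:2601.02119.

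[La] M. Lackenby, *The efficient certification of knottedness and Thurston norm*, Adv. Math. 387 (2021).

[Li] R. Lipshitz, *A cylindrical reformulation of Heegaard Floer homology*, Geom. Topol. 10 (2006).

[LOT] R. Lipshitz, P. Ozsváth, D. Thurston, *Bordered Heegaard Floer homology*, Mem. Amer. Math. Soc. 254 (2018).

[MOS] C. Manolescu, P. Ozsváth, S. Sarkar, *A combinatorial description of knot Floer homology*, Ann. of Math. 169 (2009).

[OS1] P. Ozsváth, Z. Szabó, *Holomorphic disks and knot invariants*, Adv. Math. 186 (2004).

[OS2] P. Ozsváth, Z. Szabó, *Heegaard Floer homology and alternating knots*, Geom. Topol. 7 (2003).

[P] I. Petkova, *Cables of thin knots and bordered Heegaard Floer homology*, Quantum Topol. 4 (2013).

[S+] A. Schmidhuber, M. Reilly, P. Zanardi, S. Lloyd, A. Lauda, *A quantum algorithm for Khovanov homology*, arXiv:2501.12378.

[SW] S. Sarkar, J. Wang, *An algorithm for computing some Heegaard Floer homologies*, Ann. of Math. 171 (2010).

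[V] L. Valiant, *The complexity of enumeration and reliability problems*, SIAM J. Comput. 8 (1979).

[Z] R. Zarev, *Bordered Floer homology for sutured manifolds*, arXiv:0908.1106.
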